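# Fractal Dimension and Entanglement of Extended States in the Quantum Random Energy Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum random energy model is the Anderson model on the hypercube $\{-1,1\}^N$ with a Gaussian potential of variance $N$. For every transverse field, and throughout the extended phase, we prove that the eigenvector at a typical energy $N\epsilon$ is spread over $e^{Ns(\epsilon)+o(N)}$ configurations, and we compute $s(\epsilon)$. It is strictly smaller than the classical entropy. It agrees with the Rosenzweig–Porter prediction near the mobility edge and exceeds that prediction for small $\epsilon$. We also determine the lifetime of a classical configuration and the entanglement entropy density of the eigenvectors. The main ingredient is a resonance argument that works on all exponential scales down to the level spacing.

## 1. Introduction

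### 1.1. Background

Anderson [And58] predicted that disorder can confine the eigenvectors of a quantum Hamiltonian. On the Bethe lattice, the transition from confined to extended states was described by Abou-Chacra, Thouless, and Anderson [ATA73]. Aggarwal and Lopatto [AL25] proved that it takes place at sharp mobility edges when the degree is large, building on work of Aizenman and Warzel [AW13].

One reason for the interest in the Bethe lattice is that it stands in for the configuration space of an interacting system [AGKL97, BAA06]. The actual configuration space of $N$ spins is the hypercube, which is finite and has many short cycles. There the basic question is quantitative: over how many of the $2^N$ configurations does an eigenvector spread? It was proposed in [AGKL97] that many-body states can be extended without being ergodic. Such states occupy many configurations, but only a vanishing fraction of those with the right energy.

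A standard test case is the quantum random energy model (QREM), for which Laumann, Pal, and Scardicchio [LPS14] predicted a mobility edge. Faoro, Feigel'man, and Ioffe [FFI19] compared the QREM with the Rosenzweig–Porter matrix ensemble and predicted a non-ergodic phase with an explicit fractal dimension. Smelyanskiy, Kechedzhi, Boixo, Neven, and Altshuler [SKBNA19] found the same formula in part of the phase diagram. They argued that elsewhere the width of a level is set by its nearest resonance. Further approximations are studied in [BFSTV21]. These derivations are not rigorous. On the mathematical side, Manai and Warzel [MW23] described the eigenvectors near the ends of the spectrum.

In this article, we compute the fractal dimension and the entanglement entropy in the whole extended phase, for every transverse field.

### 1.2. Results

Let $Q=\{-1,1\}^N$, and let $A=\sum_i\sigma_i^x$ be its adjacency matrix. Fix $\Gamma>0$. The QREM is
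$$H=\Gamma A+U,$$
where $U$ is diagonal with independent centered Gaussian entries of variance $N$. The largest entry of $U$ is about $N\epsilon_{\max}$, where $\epsilon_{\max}=\sqrt{2\ln2}$. By symmetry, we consider only positive energies.

The spectrum of $H$ is almost surely simple. For $E\in\mathbb R$, let $\hat E$ be the eigenvalue nearest to $E$, and let $\phi_E$ be its real unit eigenvector. We write $G(z)=(H-z)^{-1}$, and $e_\sigma$ for the basis vector at $\sigma$.

**Definition 1.1.** Let $h(x)=-x\ln x-(1-x)\ln(1-x)$ and $b(y)=2\Gamma\sqrt{y(1-y)}$. For $x\in[0,1/2]$, set
$$\Phi(x,\epsilon)=\int_0^x\operatorname{arccosh}\max\{1,\epsilon/b(y)\}\,dy .$$
Let $\epsilon_c$ be the solution in $(0,\Gamma)$ of $h\big(\frac12-\frac{\epsilon}{2\Gamma}\big)=\epsilon^2$. For $0<\epsilon<\epsilon_c$, let $x_*\in(0,1/2)$ be the solution of
$$h(x_*)-2\Phi(x_*,\epsilon)=\epsilon^2,$$
which exists and is unique by Lemma 3.1. Set
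$$s(\epsilon)=\ln2-h(x_*),\qquad \alpha(\epsilon)=h(x_*)-\epsilon^2/2 .$$
For $\epsilon\ge\epsilon_c$, set $s=0$ and $\alpha=\infty$. The classical entropy is $\beta(\epsilon)=\ln2-\epsilon^2/2$.

In the three theorems below, $E$ is uniform on $(0,N\epsilon_{\max})$ and independent of $U$. The functions $s$ and $\alpha$ are evaluated at $E/N$, and $N\to\infty$.

**Theorem 1.2.** *For every $\kappa>0$, the following hold with probability tending to one.*

1. *If $E<N\epsilon_c$, then the sites satisfying*
$$e^{-N(s+\kappa)}\le\phi_E(\sigma)^2\le e^{-N(s-\kappa)}$$
*carry at least $1-\kappa$ of the mass $\sum_\sigma\phi_E(\sigma)^2$.*
2. *If $E>N\epsilon_c$, then $\max_\sigma\phi_E(\sigma)^2\ge1-\kappa$.*

The main assertion is the first one; the second comes out of the same upper bound. The Shannon entropy of $\phi_E^2$ is therefore $Ns+o(N)$, and the fractal dimension is $s/\ln2$. Since $0<s\le\ln2-\epsilon^2<\beta$ on $(0,\epsilon_c)$, these states are extended and non-ergodic.

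**Remark 1.3.** The function $\Phi(\cdot,\epsilon)$ increases strictly up to $x_t=\frac12(1-\sqrt{1-\epsilon^2/\Gamma^2})$ and is constant afterwards. By Lemma 3.1,
$$s(\epsilon)\ge h\Big(\frac12-\frac\epsilon{2\Gamma}\Big)-\epsilon^2,$$
with equality exactly when $x_*\ge x_t$. The right side is the prediction of [FFI19] in our normalization. Equality holds near $\epsilon_c$, where $x_*\to1/2$. It fails for small $\epsilon$, because $h(x_*)=O(\epsilon^2)$ while $h(x_t)/\epsilon^2\to\infty$. The second case is the nearest-resonance regime proposed in [SKBNA19].

The next theorem gives the typical local density of states on every exponential scale. It also shows that a classical configuration has lifetime $e^{N\alpha+o(N)}$.

**Theorem 1.4.** *Fix $a>0$ and a site $\sigma$, and set $\eta=e^{-aN}$.*

1. *In probability,*
$$N^{-1}\ln\operatorname{Im}G(\sigma,\sigma;E+\mathrm i\eta)+a-\min\{(a-\alpha)_+,s\}\to0 .$$
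2. *Replace $U(\sigma)$ by $E$. Then the averaged return probability*
$$\mathcal P=2\eta\int_0^\infty e^{-2\eta t}\,|\langle e_\sigma,e^{-\mathrm itH}e_\sigma\rangle|^2\,dt$$
*tends in probability to $1$ on the event $\{a<\alpha\}$ and to $0$ on the event $\{a>\alpha\}$.*

For $f\in(0,1)$, let $\mathcal S_f(\phi)$ be the von Neumann entropy of the reduced state of $\phi$ on the first $\lfloor fN\rfloor$ spins.

**Theorem 1.5.** *For every $f\in(0,1)$, in probability,*
$$N^{-1}\mathcal S_f(\phi_E)-\min\{f\ln2,\ (1-f)\ln2,\ s\}\to0 .$$

**Remark 1.6.** These theorems give convergence in measure with respect to the energy density. Some energies are expected to be exceptional, since the eigenvalues of $\Gamma A$ should give rise to narrow bands of states of a different kind [SKBNA19]. We make no claim about those states, about energies of order $o(N)$, or about level statistics.

### 1.3. Related Works

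Non-ergodic extended states were predicted for the Rosenzweig–Porter ensemble in [KKCA15] and established in [vSW19, Ben20]. Those proofs use independent random couplings between all pairs of sites, whereas the hopping in the QREM is deterministic and local. The mobility edge of [AL25] was carried over to random regular graphs in [LL26]. For rigorous work on localization in other spin systems, see [Imb16, YNL24].

We borrow several tools. The proof of Lemma 2.1 adapts an argument of [MW23]. The count of resonances in Section 7 follows the strategy of [AW13]. We also use exponential weights as in [CT73], averaging over one or two potentials as in [SW86, AM93, Min96], and the sparsification of matrices from [AMc07].

### 1.4. Proof Ideas

Sites whose potential is close to $E=N\epsilon$ have density about $r=e^{-N\epsilon^2/2}$. We remove these large potentials and study the resulting background operator. Its resolvent at distance $xN$ has size $e^{-N(\Phi(x,\epsilon)+h(x)/2)}$. Multiplying by $r\binom N{xN}$ gives the expected number of sites at that distance which resonate with a given one. This number first reaches one at $x=x_*$, where the amplitude is $\gamma=e^{-N\alpha}$. We show that $\gamma$ is the width of a level. The level spacing is $\delta=e^{-N\beta}$, and $\gamma/\delta=e^{Ns}$.

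*1. Upper bound.* Hops with amplitude larger than $\gamma$ are summable in absolute value. The remaining hops are controlled in $\ell^2$ by averaging over the energy.

*2. Off-diagonal entries.* Perturbation theory diverges for $\delta\ll\operatorname{Im}z\ll\gamma$. We show that typical entries of $G$ nevertheless differ from those of the background resolvent by much less than $\gamma$. The Ward identity gives this for two independent sites. Since the error is essentially a Gram matrix, Fourier analysis on $Q$ transfers the bound to pairs at distance $x_*N$.

*3. Lower bound.* By the second step, resonances at a distance slightly above $x_*N$ are nearly pairwise independent, so a typical site has one. Such a resonance multiplies the width of the site by an exponentially large factor, unless the width is already close to $\gamma$. We iterate this finitely many times.

For Theorem 1.5, we show that a state with too little entanglement would yield an impossibly short description of part of a random set.

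## 2. Proof Outline

We fix notation in Sections 2.1 and 2.2 and state the intermediate results in Sections 2.3 and 2.4. Theorems 1.2 and 1.4 are deduced in Section 2.5. Theorem 1.5 is proved in Section 9.

### 2.1. Notation and Conventions

We write $d(\sigma,\tau)$ for the Hamming distance and $\mathbb S_d(\sigma)$ for the sphere of radius $d$. The symbol $\operatorname{avg}$ denotes a uniform average, and $\operatorname{avg}_d$ is the average over pairs at distance $d$.

We condition on $|U(\sigma)|\le N^2$ for all $\sigma$. This preserves independence and changes probabilities by at most $e^{-N^2}$. Let $\rho$ be the resulting density of $U(\sigma)$.

From now on, fix $\epsilon\in(0,\epsilon_{\max})\setminus\{\epsilon_c\}$ and a small $\varpi>0$. Evaluate $s,\alpha,\beta,x_*$, and $\Phi(x)$ at $\epsilon$, and set
$$I=[N(\epsilon-\varpi),N(\epsilon+\varpi)],\qquad r=e^{-N\epsilon^2/2},\qquad\delta=(2^Nr)^{-1},\qquad\gamma=e^{-N\alpha}.$$
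All statements hold for $\varpi$ small enough, depending on the fixed parameters, and for $N$ large enough, depending also on $\varpi$. Constants $C$ may depend on $\varpi$. Exponential rates $c,c_1,\dots>0$ never do. We write $u\lesssim v$ if, for every fixed $\kappa>0$, we have $u\le e^{\kappa N}v$ in this sense.

### 2.2. Resolvent

Write $z=E+\mathrm i\eta$. Let $G^{(\sigma)}$ be the resolvent of $H$ with the site $\sigma$ deleted, extended by zero. Set
$$\psi_\sigma=e_\sigma-\Gamma G^{(\sigma)}Ae_\sigma,\qquad\Sigma_\sigma=\Gamma^2\langle Ae_\sigma,G^{(\sigma)}Ae_\sigma\rangle .$$
Neither depends on $U(\sigma)$. The Schur complement formula gives
$$G(\sigma,\sigma)=\frac1{U(\sigma)-z-\Sigma_\sigma},\qquad G=G^{(\sigma)}+G(\sigma,\sigma)\psi_\sigma\psi_\sigma^{\mathsf T}.\tag{2.1}$$
By the spectral theorem, $\|\psi_\sigma\|$ is nonincreasing in $\eta$, and
$$\eta\|\psi_\sigma\|^2=\eta+\operatorname{Im}\Sigma_\sigma,\qquad|\partial_z\Sigma_\sigma|\le\|\psi_\sigma\|^2-1.\tag{2.2}$$
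Almost surely, a unit eigenvector $\phi$ with eigenvalue $E'$ and $\phi(\sigma)\ne0$ satisfies
$$\phi=\phi(\sigma)\psi_\sigma(E'),\qquad\phi(\sigma)^2=\|\psi_\sigma(E')\|^{-2}.\tag{2.3}$$

### 2.3. Background Operator

Let $\epsilon_0=\epsilon-2\varpi$ and $S=\{\sigma:|U(\sigma)|>\epsilon_0N\}$. Set $W=U$ outside $S$. On $S$, sample $W$ independently from $\rho$ conditioned on $[-\epsilon_0N,\epsilon_0N]$. Then $W$ has i.i.d. entries and is independent of $S$ and $U|_S$. Define
$$H_0=\Gamma A+W,\qquad K(z)=(H_0-z)^{-1},\qquad X=U-W .$$
The next two lemmas are proved in Section 4.

**Lemma 2.1.** *There is a deterministic set $\mathcal R\subset I$ with $|I\setminus\mathcal R|=o(N)$, which is a disjoint union of intervals of length $N^{-5}$, called windows. There is also an event $\Omega$, determined by $W$ and of probability at least $1-e^{-N^2}$. On $\Omega$, for all $\sigma$ and all $z$ within $N^{-4}$ of $\mathcal R$,*
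$$\|K\|\le N,\qquad\|Ke_\sigma-K(\sigma,\sigma)e_\sigma\|\le CN^{-3/2},\qquad|K(\sigma,\sigma)^{-1}-W(\sigma)+z|\le C .$$
*With probability $1-o(1)$, we also have $\|AK\mathbf 1_S\|\le N^{-1/3}$ for all such $z$.*

Under $\mathbb P$, the energy $E$ is henceforth uniform on $\mathcal R$ and independent of $(U,W)$. This law is invariant under the symmetries of $Q$, which act transitively on pairs at a given distance.

**Lemma 2.2.**

1. *On $\Omega$, for all $\sigma$, all $d$, and all $z$ within $N^{-4}$ of $\mathcal R$,*
$$\sum_{\tau\in\mathbb S_d(\sigma)}|K(\sigma,\tau)|^2\lesssim e^{-2N\Phi(x)},\qquad x=\min\{d,N-d\}/N .$$
2. *Fix $x\in(0,1/2)$ and $\kappa>0$. If $d(\sigma,\tau)=\lfloor xN\rfloor$, then*
$$\mathbb P\big(|K(\sigma,\tau;E)|\ge e^{-N(\Phi(x)+h(x)/2+\kappa)}\big)\to1 .$$

### 2.4. Resolvent Estimates

The following three propositions are proved in Sections 5, 6, and 7.

**Proposition 2.3.** *Fix $\kappa\in(0,1)$. Let $\eta\in[0,N^{-5}]$ be constant on each window, and let $F\subset Q\setminus\{\sigma\}$. With probability at least $1-e^{-cN}$,*
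$$C^{-1}\le N|G(\sigma,\sigma)|\le C,\qquad|\Sigma_\sigma|\le C,\qquad\|\psi_\sigma\|^2\le1+\frac CN+\frac{e^{\kappa N}\gamma}{\max\{\eta,\delta\}},\tag{2.4}$$
*and, if $\epsilon<\epsilon_c$,*
$$\sum_{\tau\in F}\mathbf 1\{|U(\tau)-E|\le N^{3/4}\}\,|\psi_\sigma(\tau)|\le e^{\kappa N}(1+|F|r\gamma).\tag{2.5}$$

**Proposition 2.4.** *Let $\epsilon<\epsilon_c$, fix $a\in(\alpha,\beta)$, and set $\eta=e^{-aN}$. There is $c_1>0$ such that, whenever $x_*N\le d(\sigma,\tau)\le(1-x_*)N$,*
$$\mathbb P\big(|G(\sigma,\tau)-K(\sigma,\tau)|>\gamma e^{-c_1N}\big)\le e^{-c_1N}.$$

**Proposition 2.5.** *In the setting of Proposition 2.4, fix $\kappa>0$. Then $\mathbb P(\eta\|\psi_\sigma\|^2\ge\gamma e^{-\kappa N})\to1$.*

The last lemma, proved in Section 8, passes from a typical energy to an eigenvalue.

**Lemma 2.6.** *Let $\mathcal B_\sigma(E')$ be events determined measurably by $E'$ and $(U(\tau))_{\tau\ne\sigma}$. Suppose that $\max_\sigma\mathbb P(\mathcal B_\sigma(E))\to0$. Then the mass of $\phi_E$ on the sites where $\mathcal B_\sigma(\hat E)$ holds or $|U(\sigma)-\hat E|>N^{3/4}$ tends to zero in probability.*

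### 2.5. Proof of Main Results

The functions $s$ and $\alpha$ are continuous on $(0,\epsilon_c)$. By a covering argument and Lemma 2.1, it suffices to prove each claim under $\mathbb P$, up to an arbitrary tolerance $\kappa$.

Let $\eta=e^{-aN}$ with $a\in(0,\infty]$. By (2.4),
$$\|\psi_\sigma\|\to1\text{ in probability, if }\epsilon>\epsilon_c\text{ or }a<\alpha.\tag{2.6}$$
If $\epsilon<\epsilon_c$, then $s=\beta-\alpha$, and with probability tending to one,
$$\big|N^{-1}\ln\|\psi_\sigma\|^2-\min\{(a-\alpha)_+,s\}\big|\le\kappa.\tag{2.7}$$
The upper bound is (2.4). The lower bound is trivial for $a\le\alpha$, and it is Proposition 2.5 for $\alpha<a<\beta$. For $a\ge\beta$, it follows by monotonicity in $\eta$.

*Proof of Theorem 1.2.* Take $a=\infty$. Apply Lemma 2.6 to the failure of (2.7) if $\epsilon<\epsilon_c$, and to the event $\|\psi_\sigma\|^2>1+\kappa$ otherwise. Then use (2.3). ∎

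*Proof of Theorem 1.4.* By (2.1) and (2.2), $\operatorname{Im}G(\sigma,\sigma)=\eta\|\psi_\sigma\|^2|G(\sigma,\sigma)|^2$. The first part follows from (2.4), (2.6), and (2.7).

For the second part, let $U(\sigma)$ be uniform on $I$. Plancherel's theorem gives
$$\mathcal P=\frac\eta\pi\int|G(\sigma,\sigma;E'+\mathrm i\eta)|^2\,dE'=\int\|\psi_\sigma(E'+\mathrm i\eta)\|^{-2}\,\frac{\operatorname{Im}G(\sigma,\sigma;E'+\mathrm i\eta)}\pi\,dE'.$$
Sample $E'$ from the probability density $\pi^{-1}\operatorname{Im}G(\sigma,\sigma;\cdot+\mathrm i\eta)$. Integrating (2.1) over $U(\sigma)$ shows that, given the other potentials, $E'$ has density at most $|I|^{-1}$. The spectral measure of $e_\sigma$ has mean $U(\sigma)$ and variance $\Gamma^2N$, so $E'\in I$ with probability $1-o(1)$. Up to $o(1)$ in total variation, $E'$ is therefore uniform on $I$ and independent of the other potentials. Hence the mean of $\mathcal P$ is $\mathbb E\|\psi_\sigma\|^{-2}+o(1)$. Now use (2.6) and (2.7). ∎

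## 3. Miscellaneous Preliminaries

This section records the properties of our exponents, two known inequalities, and a lemma on the hypercube. Set $\ell(x)=h(x)/2-\Phi(x)$.

**Lemma 3.1.** *If $\epsilon\ge\Gamma$, then $\ell\le0$. If $\epsilon<\Gamma$, then $\ell$ increases strictly on $[0,1/2]$ from $0$ to $\frac12h(\frac12-\frac\epsilon{2\Gamma})$. Consequently, $\max\ell<\epsilon^2/2$ for $\epsilon>\epsilon_c$. For $\epsilon<\epsilon_c$, the point $x_*$ is well defined and continuous in $\epsilon$, and*
$$\gamma=re^{-2N\Phi(x_*)}=e^{-N(\Phi(x_*)+h(x_*)/2)},\qquad r\gamma=e^{-Nh(x_*)}.\tag{3.1}$$

*Proof.* We have $h'(x)/2=\operatorname{arccosh}(\Gamma/b(x))$, which determines the sign of $\ell'$. For $u=\epsilon/\Gamma<1$,
$$\partial_u\Phi(\tfrac12,u\Gamma)=\int_0^{x_t}\frac{dy}{\sqrt{u^2-4y(1-y)}}=\tfrac12\operatorname{artanh}u=-\tfrac12\,\partial_uh\Big(\frac{1-u}2\Big).$$
Since $\ell=0$ when $u=1$, this gives $\ell(1/2)$. The remaining claims follow from the definitions. ∎

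**Lemma 3.2** ([Tro12, Theorem 1.6])**.** *Let $Z_k$ be independent centered $n_1\times n_2$ matrices with $\|Z_k\|\le R$. Suppose that $\|\sum_k\mathbb EZ_kZ_k^*\|$ and $\|\sum_k\mathbb EZ_k^*Z_k\|$ are at most $v$. Then*
$$\mathbb P\Big(\Big\|\sum_kZ_k\Big\|\ge t\Big)\le(n_1+n_2)\exp\Big(-\frac{t^2/2}{v+Rt/3}\Big).$$

**Lemma 3.3** ([Min96, GV07])**.** *If $\mathsf M$ is a $2\times2$ matrix with positive definite imaginary part, then*
$$\iint\det\operatorname{Im}\big(\operatorname{diag}(u,u')-\mathsf M\big)^{-1}\,du\,du'\le\pi^2 .$$

The next lemma is an elementary form of small-set expansion (see [OD14]) for Gram matrices.

**Lemma 3.4.** *Let $p_\sigma,q_\sigma$ be vectors of norm at most one, and set $\mathcal C(\sigma,\tau)=|\langle p_\sigma,q_\tau\rangle|^2$. For $0<d<N$ and $u\in(0,1/2)$,*
$$\operatorname{avg}_d\mathcal C\le(N+1)\Big(e^{Nh(u)}\operatorname{avg}_{\sigma,\tau}\mathcal C+|1-2d/N|^{uN}\Big).$$

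*Proof.* For $T\subset\{1,\dots,N\}$, set
$$\widehat{\mathcal C}(T)=\operatorname{avg}_{\sigma,\tau}\mathcal C(\sigma,\tau)\prod_{i\in T}\sigma_i\tau_i.$$
Since $\mathcal C\ge0$, we have $|\widehat{\mathcal C}(T)|\le\widehat{\mathcal C}(\varnothing)$. Also, $\widehat{\mathcal C}(T)$ is the inner product of the Fourier coefficients of $p\otimes\bar p$ and $q\otimes\bar q$. Parseval's identity therefore gives $\sum_T|\widehat{\mathcal C}(T)|\le1$.

Let $\sigma$ be uniform, and obtain $\tau$ by flipping each spin independently with probability $d/N$. The mean of $\mathcal C$ is then $\sum_T(1-2d/N)^{|T|}\widehat{\mathcal C}(T)$. Split this sum at $|T|=uN$, and note that $d(\sigma,\tau)=d$ with probability at least $(N+1)^{-1}$. ∎

## 4. Estimates on the Background Operator

We prove Lemma 2.1 in Section 4.1, and the two parts of Lemma 2.2 in Sections 4.2 and 4.3.

### 4.1. Spectral Gaps

Let $P$ be the spectral projection of $A$ onto $\{|A|>N^{11/20}\}$. It commutes with the symmetries of $Q$. Hoeffding's inequality gives $q=P(\sigma,\sigma)\le2\exp(-N^{1/10}/2)$.

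Let $V$ be diagonal with i.i.d. entries in $[-1,1]$. By Lemma 3.2 with $R=2q$ and $v=q$, we have $\|P(V-\mathbb EV)P\|\le N^{-20}$ outside an event of probability $e^{-N^3}$. Let $\Omega$ be the event that this holds for $V=(W/\epsilon_0N)^j$, $1\le j\le N$, and for the indicator of $T_W=\{|W|>N^{3/4}\}$.

Call $T\subset Q$ *thin* if $\|P\mathbf 1_T\|\le N^{-9}$. In that case $\|A\mathbf 1_T\|\le2N^{11/20}$. Spheres of radius one are thin, $T_W$ is thin on $\Omega$, and $S$ is thin with probability $1-o(1)$.

*Proof of Lemma 2.1.* Work on $\Omega$, and let $E$ be real with $\epsilon-\varpi\le|E|/N\le\Gamma+2$. Set $D=(W-E)^{-1}$, $m=\mathbb ED(\sigma)$, and $\tilde D=D-m$. Then
$$\|D\|\le C/N,\qquad\|P\tilde DP\|\le N^{-19},\qquad\|\tilde DP\|\le CN^{-3/2}.$$
The second bound follows by expanding $D$ in powers of $W$. The third follows from $|D+E^{-1}|\le C|W|/N^2$ and $\|PW^2P\|\le2N$.

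Call $E$ *regular* if $\|(1+\Gamma mA)^{-1}\|\le N^{21/20}$. We have $|m|\ge(CN)^{-1}$ and $\partial_E(-1/m)=\mathbb ED(\sigma)^2/m^2\ge1$. Since $A$ has $N+1$ distinct eigenvalues, the irregular energies have measure $O(N^{19/20})$. Divide $I$ into intervals of length $N^{-5}$, and let $\mathcal R$ be the union of those containing a regular energy.

Let $E$ be regular and suppose that $(H_0-E)\varphi=v$. Then $\varphi=Dv-\Gamma DA\varphi$. With $v'=ADv$, $\xi_1=PA\varphi$, and $\xi_2=(1-P)A\varphi$, we obtain
$$\xi_2=(1-P)v'-\Gamma(1-P)A(\tilde D\xi_1+D\xi_2),$$
$$(1+\Gamma mA)\xi_1=Pv'-\Gamma AP\tilde D(\xi_1+\xi_2).$$
The first equation gives
$$\|\xi_2-(1-P)v'\|\le CN^{-19/20}\|\xi_1\|+CN^{-9/20}\|v'\|.$$
Inserting this in the second and absorbing the terms with $\xi_1$ yields
$$\|A\varphi\|\le CN^{21/20}\big(\|Pv'\|+N\|P\tilde D(1-P)v'\|\big)+CN^{1/10}\|v'\|.\tag{4.1}$$
Since $\|v'\|\le C\|v\|$, we conclude that $\|K(E)\|\le CN^{1/20}$.

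Suppose that $v$ is supported on a thin set $T$. Then $\|v'\|\le CN^{-9/20}\|v\|$. Moreover, $v'$ is supported on a union $T'$ of $N$ translates of $T$, and $\|P\mathbf 1_{T'}\|\le N^{-8}$. The last term of (4.1) thus dominates, and
$$\|AK(E)\mathbf 1_T\|\le CN^{-7/20},\qquad\|K(E)\mathbf 1_T\|\le C/N .$$
Taking $T=\mathbb S_1(\sigma)$ gives $\|(K-D)e_\sigma\|=\Gamma\|KADe_\sigma\|\le CN^{-3/2}$. Hence
$$K(\sigma,\sigma)=D(\sigma)\big(1-\Gamma\langle Ae_\sigma,Ke_\sigma\rangle\big)=D(\sigma)\big(1+O(N^{-1})\big).$$
This proves the claims at regular energies. They extend to $|z-E|\le2N^{-4}$, where $\|K(z)-K(E)\|\le N^{-3}$. ∎

### 4.2. Upper Bound on Tunneling

Define $g\colon\mathbb C\to[0,\infty)$ by $g(\cosh w)=|\operatorname{Re}w|$. Its sublevel sets are filled ellipses centered at zero. Extend $\Phi$ by $\Phi(x,\zeta)=\int_0^xg(\zeta/b(y))\,dy$. This function is continuous, so the next lemma implies the first part of Lemma 2.2.

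**Lemma 4.1.** *On $\Omega$, uniformly in $\sigma$, in $d\le N/2$, and in $\zeta$ in a compact subset of $\{|\zeta|>\epsilon_0\}$ with $N\zeta\notin\operatorname{spec}H_0$,*
$$\|\mathbf 1_{\{d(\sigma,\cdot)\ge d\}}K(N\zeta)e_\sigma\|\le(1+\|K(N\zeta)\|)\,e^{-N\Phi(d/N,\zeta)+o(N)}.$$

*Proof.* Fix $\kappa>0$, and consider the nonincreasing function
$$\lambda(y)=\min\{\kappa^{-1},(g(\zeta/b(y))-\kappa)_+\}.$$
On the compact set of pairs $(y,\zeta)$ with $g(\zeta/b(y))\ge\kappa$, the point $\zeta$ lies outside the convex set $\mathcal E_y=b(y)\{g\le\lambda(y)\}$. Projecting $\zeta$ onto $\mathcal E_y$ gives a continuous choice of unit complex numbers $n(y)$ such that
$$\operatorname{Re}(n(y)\zeta)\ge\nu(y)+C^{-1},\qquad\nu(y)=\max_{w\in\mathcal E_y}\operatorname{Re}(n(y)w)\ge0 .$$

Let $d_1\le d$ be maximal with $\lambda(d_1/N)>0$, and let $\mathbb B$ be the ball of radius $d_1$ around $\sigma$. On $\mathbb S_j(\sigma)$, set $\Psi=\sum_{i<j}\lambda(i/N)$ and $n=n(j/N)$.

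Let $u$ be supported in $\mathbb B$, with restrictions $u_j$ to the spheres. Write $\langle u_{j+1},Au_j\rangle=w_je^{\mathrm i\vartheta_j}$, where $0\le w_j\le\sqrt{(j+1)(N-j)}\,\|u_j\|\|u_{j+1}\|$. Then
$$\begin{aligned}\operatorname{Re}\langle u,n\,\Gamma e^\Psi Ae^{-\Psi}u\rangle&=\sum_j2\Gamma w_j\operatorname{Re}\big(n(j/N)\cosh(\lambda(j/N)+\mathrm i\vartheta_j)\big)+o(N)\|u\|^2\\&\le N\sum_j(\nu(j/N)+o(1))\|u_j\|^2 .\end{aligned}$$
Thus every restriction of $N\zeta-\Gamma e^\Psi Ae^{-\Psi}$ to a subset of $\mathbb B$ has an inverse of norm at most $C/N$.

Since $T_W$ is thin, the restriction of $e^\Psi(N\zeta-H_0)e^{-\Psi}$ to $\mathbb B$ is within $O(N^{3/4})$ of a direct sum. One summand is the above restriction to $\mathbb B\setminus T_W$, and the other is $N\zeta-W$ on $\mathbb B\cap T_W$. So this operator also has an inverse of norm at most $C/N$.

Consequently, $\tilde\psi=(H_0|_{\mathbb B}-N\zeta)^{-1}e_\sigma$ satisfies $\|e^\Psi\tilde\psi\|\le1$. Finally,
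$$Ke_\sigma=\tilde\psi-\Gamma K\mathbf 1_{\mathbb B^c}A\tilde\psi,$$
and on $\mathbb S_{d_1}(\sigma)$ we have $\Psi\ge N\int_0^{d/N}\lambda(y)\,dy-\kappa^{-1}$. This integral tends to $\Phi(d/N,\zeta)$ uniformly as $\kappa\to0$. ∎

### 4.3. Lower Bound on Tunneling

*Proof of the second part of Lemma 2.2.* Work on $\Omega$, and set $d=\lfloor xN\rfloor$. The set
$$\mathcal D=\{|\zeta|\le\epsilon-\varpi\}\cup[-\Gamma-2,\Gamma+2]$$
contains the spectrum of $H_0/N$. Let $\omega$ be its equilibrium measure and $e^v$ its capacity. Then $\int\ln|\zeta-p|\,d\omega(\zeta)\ge v$ for all $p$, with equality for $p\in\mathcal D$ [Ran95].

The measure $\omega$ is the pullback of an arcsine law under $\zeta\mapsto\zeta+(\epsilon-\varpi)^2/\zeta$. Its density on $\partial\mathcal D$ is therefore positive almost everywhere. It is bounded except for inverse square root singularities at $\pm(\Gamma+2)$.

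For $\tau\in\mathbb S_d(\sigma)$, define
$$u_\tau(\zeta)=N^{-1}\ln|N\zeta K(\sigma,\tau;N\zeta)|+\Phi(x,\zeta)+h(x)/2 .$$
The rational function in the logarithm has its poles in $\mathcal D$ and is asymptotic to $-d!\,(\Gamma/N\zeta)^d$ at infinity. By factoring it, we see that the first term has $\omega$-integral at least $\int_0^x\ln(\Gamma y)\,dy-xv-o(1)$.

Next, $g(\zeta/b)-\ln(2/b)$ is the logarithmic potential of the arcsine law on $[-b,b]$. So the second term has $\omega$-integral $\int_0^x\ln(2/b(y))\,dy+xv$. The two $y$-integrals add up to $-h(x)/2$. Hence
$$\int u_\tau\,d\omega\ge-o(1).\tag{4.2}$$

By Lemma 4.1 and Jensen's inequality,
$$\operatorname{avg}_\tau(u_\tau)_+\le o(1)+k_N,\qquad k_N=N^{-1}\ln(1+\|K(N\zeta)\|).$$
We have $k_N\to0$ in $\omega$-measure. On the circle this follows from $\|K(z)\|\le|\operatorname{Im}z|^{-1}$, and on the real segments from the bound at regular energies. Summing over the eigenvalues of $H_0$ gives $\int\|K(N\zeta)\|^{1/4}d\omega\le C2^N$, so the $k_N$ are uniformly integrable.

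Together with (4.2), this shows that $\operatorname{avg}_\tau\int|u_\tau|\,d\omega\to0$, uniformly on $\Omega$. Lebesgue measure on $I/N$ is absolutely continuous with respect to $\omega$. The claim follows by symmetry and the continuity of $\Phi$. ∎

## 5. Upper Bounds

The goal of this section is Proposition 2.3. In this section and the next, we fix $W\in\Omega$ and a window $J$. We write $\mathbf E$ and $\mathbf P$ for the average over $X$ and $E\in J$. The entries $X_\tau$ are independent under $\mathbf P$, and all bounds are uniform in $W$ and $J$.

Unless otherwise stated, $e^{-10N}\le\eta\le N^{-5}$. Set $\mathcal T=X-XGX$. The resolvent identity gives
$$G=K-K\mathcal TK,\qquad\mathcal TK=XG,\qquad K\mathcal T=GX.\tag{5.1}$$

### 5.1. Averaging over One Site

**Lemma 5.1.** *Set $\hat r=N^6e^{-N\epsilon_0^2/2}$, so that $\hat r\lesssim r$.*

1. *For all $\sigma$ and $\tau$,*
$$\mathbf E|X_\tau G(\tau,\sigma)|\le\hat r\,\mathbf E|G(\tau,\sigma)|,\qquad\mathbf E\|X_\tau Ge_\tau\|\le\hat r\,\mathbf E\|Ge_\tau\|,$$
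$$\mathbf E|\mathcal T(\sigma,\tau)|\le\hat r\mathbf 1_{\sigma=\tau}+\hat r^2\,\mathbf E|G(\sigma,\tau)|.$$
2. *Let $\theta>0$, and let a vector $v$ and a seminorm $p$ depend only on $E$. Set $\varphi=Gv$ and $\mathcal Z=\theta+p(\varphi,X\varphi)$. If $\mathcal Z\le e^{100N}\theta$ always holds, then*
$$\mathbf E\big[|X_\tau\varphi(\tau)|/\mathcal Z\big]\le\hat r\,\mathbf E\big[|\varphi(\tau)|/\mathcal Z\big].$$

*Proof.* A superscript $\tau$ means that $X_\tau$ is replaced by zero. Since $X_\tau=0$ with probability at least $1/2$, we have $\mathbf EF^\tau\le2\,\mathbf EF$ for $F\ge0$.

The event $X_\tau\ne0$ has probability at most $e^{-N\epsilon_0^2/2}$. On it, $y=1/X_\tau$ has density at most $4N^4e^{-N\epsilon_0^2/2}$. Thus, for any $y_0\in\mathbb C$,
$$\mathbf E\big[\mathbf 1_{X_\tau\ne0}\min\{2|y-y_0|^{-1},e^{200N}\}\big]\le\hat r/2.\tag{5.2}$$

Set $\mathsf g=G^\tau(\tau,\tau)$ and $t=\mathcal T(\tau,\tau)=(y+\mathsf g)^{-1}$. Then $|t|\le e^{11N}$ and $X_\tau Ge_\tau=t\,G^\tau e_\tau$. The first part follows from (5.2), used twice for the off-diagonal entries of $\mathcal T$.

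For the second part, set $\mathsf c=X_\tau\varphi(\tau)=t\varphi^\tau(\tau)$. Then
$$\varphi=\varphi^\tau-\mathsf c\,G^\tau e_\tau,\qquad X\varphi=X^\tau\varphi+\mathsf c\,e_\tau.\tag{5.3}$$
Regard $\mathcal Z$ as a seminorm $\|\cdot\|'$ of the triple $(1,\varphi,X\varphi)$. By (5.3),
$$\mathcal Z/|t|=\|(y+\mathsf g)\mathsf a+\mathsf b\|',$$
where $\mathsf a,\mathsf b$ do not depend on $X_\tau$ and $\|\mathsf a\|'=\mathcal Z^\tau$. Let $y_0$ minimize the right side over real $y$. The triangle inequality gives $\mathcal Z/|t|\ge|y-y_0|\mathcal Z^\tau/2$. Therefore
$$\frac{|\mathsf c|}{\mathcal Z}\le\frac{|\varphi^\tau(\tau)|}{\mathcal Z^\tau}\min\{2|y-y_0|^{-1},e^{200N}\},$$
and (5.2) applies. ∎

### 5.2. Strong and Weak Hopping

Let $\bar K(\sigma,\tau)^2$ be four times the mean of $|K(\sigma,\tau;w)|^2$ over the circle of radius $4N^{-5}$ around the center of $J$. By Cauchy's formula, $|K(\sigma,\tau;z)|\le\bar K(\sigma,\tau)$.

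If $\epsilon<\epsilon_c$, fix $\lambda\in(0,\alpha/10]$ and set $\theta=\gamma e^{\lambda N}$. Otherwise, set $\theta=0$. Write $K=K_1+K_2$ and $\bar K=\bar K_1+\bar K_2$, where the first summands keep the entries with $\bar K>\theta$. We claim that, for some $c_\lambda>0$,
$$r\sum_\tau\bar K_1(\sigma,\tau)\le e^{-c_\lambda N},\qquad r\sum_\tau\bar K_2(\sigma,\tau)^2\lesssim\theta.\tag{5.4}$$

On a sphere with parameter $x$, Lemma 2.2 and the Cauchy–Schwarz inequality give
$$r\sum\bar K\lesssim e^{N(\ell(x)-\epsilon^2/2)},\qquad r\sum\bar K^2\lesssim re^{-2N\Phi(x)}.$$
For $\epsilon>\epsilon_c$, the first bound and Lemma 3.1 suffice. Otherwise, choose $x'<x_*$ with $\Phi(x_*)-\Phi(x')\le\lambda/4$, and recall (3.1). For $\bar K_1$, use the first bound when $x\le x'$, and $\bar K_1\le\bar K^2/\theta$ when $x>x'$. For $\bar K_2$, use $\bar K_2^2\le\theta\bar K$ when $x\le x_*$, and the second bound when $x>x_*$. This proves (5.4).

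Let $|G|=((H-E)^2+\eta^2)^{-1/2}$, and define
$$B=K_2\mathcal TK_2,\qquad k_\sigma=K_2e_\sigma,\qquad Y_\sigma=\||X|^{1/2}k_\sigma\|^2+\||G|^{1/2}Xk_\sigma\|^2 .$$
The matrix $|G|$ is real, so the polar decompositions of $X$ and $G$ give
$$B(\sigma,\tau)=\langle p_\sigma,q_\tau\rangle,\qquad\|p_\sigma\|^2=\|q_\sigma\|^2=Y_\sigma.\tag{5.5}$$
We also have
$$\mathbf EY_\sigma\lesssim\theta.\tag{5.6}$$
To see this, use Cauchy's formula to replace $k_\sigma(z)$ by its values on the circle, which do not depend on $E$. Then use the operator bound $\int_J|G|\,dE\le CN$, average over $X$, and apply (5.4).

For a random matrix $Z$, let $[Z]$ be the matrix with entries $\mathbf E|Z(\sigma,\tau)|$. If $\epsilon<\epsilon_c$ and $M$ has nonnegative entries, define
$$\|M\|_*=\inf\Big\{r\max_\sigma\sum_\tau M_1(\sigma,\tau)+\gamma^{-1}\max_{\sigma,\tau}M_2(\sigma,\tau)\Big\}.$$
The infimum is over nonnegative $M_1,M_2$ with $M\le M_1+M_2$ entrywise. For every $F\subset Q$,
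$$r\sum_{\tau\in F}M(\sigma,\tau)\le\|M\|_*(1+|F|r\gamma).\tag{5.7}$$

**Lemma 5.2.** *After decreasing $c_\lambda$, the following hold.*

1. $\mathbf E\|(G-K)e_\sigma\|\lesssim e^{-c_\lambda N}+\sqrt{\theta/\eta}$.
2. $\mathbf E|G(\sigma,\sigma)-K(\sigma,\sigma)|\le e^{-cN}$, *where $c$ does not depend on $\lambda$.*
3. *If $\epsilon<\epsilon_c$, then $\|[G]\|_*\lesssim1$ and $\|[G-K+B]\|_*\le e^{-c_\lambda N}$.*

*Proof.* The symmetric matrix $L=\hat r\bar K_1$ has row sums at most $\mu=e^{-c_\lambda N/2}$. By (5.1),
$$(G-K)e_\sigma=-GXK_1e_\sigma-GXk_\sigma,$$
and $\eta\|GXk_\sigma\|^2\le Y_\sigma$. By Lemma 5.1, the number $\mathsf m=\max_\sigma\mathbf E\|(G-K)e_\sigma\|$ satisfies
$$\mathsf m\le\mu(\mathsf m+N)+\max_\sigma(\mathbf EY_\sigma/\eta)^{1/2}.$$
This proves the first part.

Again by (5.1), $G-K+B=-K_1XG-GXK_1+K_1\mathcal TK_1$. Lemma 5.1 gives the entrywise bound
$$[G-K+B]\le L[G]+[G]L+L[G]L+L\bar K_1.\tag{5.8}$$
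Multiplication by $L$ on either side contracts both the largest entry and $\|\cdot\|_*$ by the factor $\mu$. The entries of $[B]$ are $\lesssim\theta$, by (5.5) and (5.6).

Taking largest entries in (5.8) shows first that the entries of $[G]$ are at most $2N$, and then that those of $[G-K]$ are $\lesssim\mu+\theta$. With the choice $\lambda=\alpha/10$ when $\epsilon<\epsilon_c$, this is the second part.

By (5.4), $\|\bar K\|_*+\|[B]\|_*\lesssim e^{\lambda N}$. So (5.8) gives $\|[G]\|_*\lesssim e^{\lambda N}$. Since $\lambda$ is arbitrary, $\|[G]\|_*\lesssim1$. Inserting this in (5.8) completes the proof. ∎

### 5.3. Conclusion

*Proof of Proposition 2.3.* With probability at least $1-e^{-cN}$, we have $X_\sigma=0$ and $|G(\sigma,\sigma)-K(\sigma,\sigma)|\le N^{-2}$. Lemma 2.1 and (2.1) then give the first two bounds of (2.4), as well as
$$\|\psi_\sigma\|^2\le1+C/N+CN^2\|(G-K)e_\sigma\|^2 .$$
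By Lemma 5.2 with $\lambda$ small and Markov's inequality, the last term is at most $N^{-1}+e^{\kappa N/4}\gamma/\eta$ with probability at least $1-e^{-cN}$.

The sites in (2.5) have $|X_\tau|\ge1$. So (2.5) follows from Lemma 5.1, (5.7), and $\|[G]\|_*\lesssim1$.

It remains to treat $0\le\eta\le\eta'$, where $\eta'=\delta e^{-\kappa N/2}$. The operator $H_0$ has no eigenvalue within $N^{-5}$ of $J$, so $H$ has at most $|S|$ eigenvalues there. Since $\mathbf E|S|\lesssim\delta^{-1}$, we have $\operatorname{dist}(E,\operatorname{spec}H)\ge\eta'$ with probability at least $1-e^{-cN}$.

On this event, $G$ varies by at most $e^{-5N}$ in norm for $0\le\eta\le e^{-10N}$. This extends to $\eta=0$ all the bounds that do not involve $\eta$. Moreover, $\|G(E+\mathrm i\eta)e_\sigma\|^2\le2\|G(E+\mathrm i\eta')e_\sigma\|^2$. This gives the last bound of (2.4) when $\epsilon<\epsilon_c$, since then $\gamma>\delta$. ∎

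## 6. Off-Diagonal Estimate

We now prove Proposition 2.4, keeping the notation of Section 5. By Lemma 5.2, the task is to bound $B$. We do so first for independent sites and then for sites at a given distance. In the first two steps, the rates $c$ do not depend on $\lambda$.

*Proof of Proposition 2.4.* Fix $\tau$, and set
$$\varphi=G(H_0-z)k_\tau=k_\tau-GXk_\tau,\qquad u=Be_\tau.$$
By (5.1),
$$u=K_2X\varphi,\qquad\varphi+u=k_\tau-K_1X\varphi.\tag{6.1}$$
Define
$$\mathcal Z_0=\theta+\sqrt{\theta\eta}\,\|\varphi\|,\qquad\mathcal Z=\mathcal Z_0+(\operatorname{avg}_\sigma|u(\sigma)|^2)^{1/2}.$$
The second part of Lemma 5.1 applies to $\mathcal Z$. Since $\eta\le\gamma\le r$, the bounds (5.4)–(5.6) give $\mathbf E\mathcal Z\lesssim\theta$.

*Step 1.* Set $\Lambda=e^{N\min\{\alpha,\beta-a\}/10}$. We claim that
$$\operatorname{avg}_\sigma\mathbf P\big(|\varphi(\sigma)|\ge\mathcal Z_0/\Lambda\big)\le e^{-cN}.\tag{6.2}$$
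Let $y=\Lambda^2\theta$, which is exponentially small. With $\mathsf g=G^\sigma(\sigma,\sigma)$, let $\mathcal F_\sigma$ be the event that
$$|\mathsf g-K(\sigma,\sigma)|\le N^{-2},\qquad\operatorname{Im}\mathsf g=\eta\|G^\sigma e_\sigma\|^2\le y,\qquad|\varphi^\sigma(\sigma)|\ge\mathcal Z_0^\sigma/\Lambda .$$
It does not depend on $X_\sigma$. By Lemma 5.2, the first two conditions and $X_\sigma=0$ hold with probability at least $1-e^{-cN}$. So it suffices to bound $\operatorname{avg}_\sigma\mathbf P(\mathcal F_\sigma)$.

On $\mathcal F_\sigma$, consider the values of $X_\sigma$ with $X_\sigma^{-1}+\operatorname{Re}\mathsf g\in[y,2y]$. By Lemma 2.1, they correspond to $U(\sigma)=E+O(1)$, so their conditional probability is $\gtrsim ry$. For these values, $\mathsf c=X_\sigma\varphi(\sigma)$ satisfies $|\mathsf c|\ge\mathcal Z_0^\sigma/(3\Lambda y)$. By (5.3),
$$\mathcal Z_0\le\mathcal Z_0^\sigma+|\mathsf c|\sqrt{\theta y}\le4\Lambda y|\mathsf c|\le8N^2\Lambda y\,|\varphi(\sigma)| .$$
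On the other hand, $\sum_\sigma|\varphi(\sigma)|^2/\mathcal Z_0^2\le(\theta\eta)^{-1}$ always holds. Taking expectations gives
$$\sum_\sigma\mathbf P(\mathcal F_\sigma)\,\frac{ry}{(\Lambda y)^2}\lesssim\frac1{\theta\eta}.$$
Thus $\operatorname{avg}_\sigma\mathbf P(\mathcal F_\sigma)\lesssim\Lambda^4\delta/\eta\le\Lambda^{-6}$, which proves (6.2).

*Step 2.* Let $\mathsf m=\operatorname{avg}_\sigma\mathbf E[|\varphi(\sigma)|/\mathcal Z]$. By Lemma 5.1 and (5.4),
$$\operatorname{avg}_\sigma\mathbf E\frac{|K_1X\varphi(\sigma)|}{\mathcal Z}\le\frac{\mathsf m}2,\qquad\operatorname{avg}_\sigma\frac{|k_\tau(\sigma)|}\theta\lesssim\sqrt{\delta/\theta}\le\sqrt{\delta/\eta}.$$
Off the event in (6.2), we have $|\varphi(\sigma)|/\mathcal Z\le\Lambda^{-1}$. On that event, we bound $\varphi$ through (6.1). The contribution of $u$ is then at most $e^{-cN/2}$, by the Cauchy–Schwarz inequality and the definition of $\mathcal Z$. After decreasing $c$, we get $\mathsf m\le e^{-cN}+\mathsf m/2$.

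Using (6.1) again, $\operatorname{avg}_\sigma\mathbf E[|u(\sigma)|/\mathcal Z]$ is exponentially small. Since $\mathbf E\mathcal Z\lesssim\theta$, the Cauchy–Schwarz inequality yields
$$\operatorname{avg}_{\sigma,\tau}\mathbf E\big(|B(\sigma,\tau)|/\theta\big)^{1/2}\le e^{-cN}.\tag{6.3}$$

*Step 3.* By (5.5), Lemma 3.4 applies to
$$\mathcal C(\sigma,\tau)=\frac{|B(\sigma,\tau)|^2}{(\theta+Y_\sigma)(\theta+Y_\tau)}.$$
We have $\mathcal C\le\mathcal C^{1/4}\le(|B|/\theta)^{1/2}$. By (6.3), there is $c_0>0$, independent of $\lambda$, such that $\operatorname{avg}_d\mathbf E\mathcal C\le e^{-c_0N}$ for $x_*N\le d\le(1-x_*)N$.

We now fix $\lambda=\min\{\alpha/10,c_0/16\}$. Consider a uniform pair at distance $d$. Outside an event of exponentially small probability, $\mathcal C\le e^{-c_0N/2}$, and both $\theta+Y_\sigma$ and $\theta+Y_\tau$ are at most $\theta e^{\lambda N}$. Then $|B(\sigma,\tau)|\le\gamma e^{-c_0N/8}$.

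Finally, $\binom Ndr\gamma\gtrsim1$ by (3.1). So (5.7) and Lemma 5.2 give
$$\operatorname{avg}_d[G-K+B]\lesssim\gamma e^{-c_\lambda N}.$$
Apply Markov's inequality and average over $W$ and $J$. By symmetry, the result holds for each pair at distance $d$. ∎

## 7. Resonances

This section proves Proposition 2.5. We call $y_\tau=\eta\|\psi_\tau\|^2$ the *width* of $\tau$. We show that a lower bound on typical widths implies an exponentially better one, until the bound is close to $\gamma$.

### 7.1. Parameter Choices

For $\tau\ne\tau'$, the restriction of $G$ to $\{\tau,\tau'\}$ is the inverse of
$$\begin{pmatrix}w&-\mathsf b\\-\mathsf b&w'\end{pmatrix},\tag{7.1}$$
where $w-U(\tau)$, $w'-U(\tau')$, and $\mathsf b$ depend on neither $U(\tau)$ nor $U(\tau')$.

There is $c_2\in(0,\min\{c_1,a-\alpha,\kappa\})$ with the following property. If $x\in[x_*,1/2]$, and $\tau,\tau'$ is a uniform pair of distinct points in $\mathbb S_{\lfloor xN\rfloor}(\sigma)$, then
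$$\mathbb P(|\mathsf b|>\gamma e^{-c_2N})\le e^{-c_2N}.\tag{7.2}$$
To see this, fix $x_1$ strictly between $x_*$ and $2x_*(1-x_*)$. By Hoeffding's inequality, $d(\tau,\tau')/N\in[x_1,1-x_1]$ outside an event of exponentially small probability. For such pairs, Lemma 2.2 and (3.1) give $\mathbb E[\mathbf 1_\Omega|K(\tau,\tau')|^2]\le\gamma^2e^{-cN}$. Now apply Proposition 2.4 and (2.4) to
$$\mathsf b=\frac{G(\tau,\tau')}{G(\tau,\tau)G(\tau',\tau')-G(\tau,\tau')^2}.$$

For $x\in(x_*,1/2)$, set $d=\lfloor xN\rfloor$ and
$$\upsilon=\frac{\ell(x)-\ell(x_*)}8,\qquad t=e^{-N(\Phi(x)+h(x)/2)},\qquad y=te^{-6\upsilon N},\qquad\eta_0=\gamma e^{\upsilon N}.$$
Then $\upsilon>0$ and $y<t<\gamma<\eta_0$. By (3.1), we may fix $x$ so close to $x_*$ that $\eta_0/y\le e^{c_2N/4}$. With these choices,
$$r\binom Ndy=e^{2\upsilon N+o(N)},\qquad N^2\gamma e^{-c_2N}=o(y).\tag{7.3}$$

### 7.2. Existence of a Resonance

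Suppose that $\mathbb P(y_\tau\ge v)\to1$ for a deterministic $v$. For $\tau\in\mathbb S_d(\sigma)$, let $\mathcal A_\tau$ be the event that
$$|\Sigma_\tau|\le C,\qquad y_\tau\ge v,\qquad|\psi_\tau(\sigma)|\ge te^{-\upsilon N},$$
$$\int_\eta^{\eta_0}\big(\|\psi_\tau(E+\mathrm i\eta')\|^2-1\big)\,d\eta'\le\frac{\eta_0}{100}.$$
It does not depend on $U(\tau)$, and $\mathbb P(\mathcal A_\tau)\to1$. The third condition follows from Lemma 2.2, Proposition 2.4, (2.4), and (7.3), since $\|K(z)-K(E)\|\le N^2\eta$. The fourth follows from monotonicity and (2.4), applied at the $O(N)$ scales $2^j\eta\le\eta_0$ with $\upsilon/2$ in place of $\kappa$.

Set $z_0=E+\mathrm i\eta_0$. On $\mathcal A_\tau$, (2.2) gives
$$|\Sigma_\tau(z)-\Sigma_\tau(z_0)|\le\eta_0/100,\qquad\operatorname{Im}\Sigma_\tau(z_0)\le\eta_0/50,\qquad y_\tau\le\eta_0.\tag{7.4}$$
Call $\tau$ *resonant* if $\mathcal A_\tau$ holds and $|U(\tau)-E-\operatorname{Re}\Sigma_\tau(z)|\le y$.

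**Lemma 7.1.** *With probability tending to one, some $\tau\in\mathbb S_d(\sigma)$ is resonant.*

*Proof.* Let $\mathcal N$ be the sum of $\rho(U(\tau))^{-1}$ over the resonant sites. Then $\mathbb E\mathcal N=(2-o(1))y\binom Nd$. The diagonal terms of $\mathbb E\mathcal N^2$ are $\lesssim y\binom Nd/r$, which is $o((\mathbb E\mathcal N)^2)$ by (7.3).

For $\tau\ne\tau'$, fix $E$ and the other potentials. Let $\mathfrak a$ be the area of the set of values $(U(\tau),U(\tau'))$ for which both sites are resonant. This pair contributes $\mathbb E\mathfrak a$ to $\mathbb E\mathcal N^2$. We bound $\mathfrak a$ in two ways.

In the notation of (7.1), resonance requires
$$|\operatorname{Re}(w-\mathsf b^2/w')|\le y,\qquad|\operatorname{Re}(w'-\mathsf b^2/w)|\le y.$$
If $|w|,|w'|\ge|\mathsf b|$, then $|\operatorname{Re}w|,|\operatorname{Re}w'|\le y+|\mathsf b|$. Each of the two remaining cases has area at most $4y|\mathsf b|$. Hence
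$$\mathfrak a\le4(y+|\mathsf b|)^2+8y|\mathsf b|.\tag{7.5}$$

By (2.1) and (7.4), a resonant site has $\eta_0\operatorname{Im}G(\tau,\tau;z_0)\ge0.9$. The restriction of $\eta_0\operatorname{Im}G(z_0)$ to $\{\tau,\tau'\}$ has eigenvalues in $[0,1]$. Its determinant is therefore at least $0.8$ when both sites are resonant. Lemma 3.3 gives
$$\mathfrak a\le13\eta_0^2.\tag{7.6}$$

Use (7.6) on the event in (7.2), and (7.5) off it. Since $\eta_0^2e^{-c_2N}=o(y^2)$, the average of $\mathbb E\mathfrak a$ over pairs is at most $(4+o(1))y^2$. Thus $\mathbb E\mathcal N^2\le(1+o(1))(\mathbb E\mathcal N)^2$, and Chebyshev's inequality completes the proof. ∎

### 7.3. Amplification

*Proof of Proposition 2.5.* Let $w=G(\tau,\tau)^{-1}$. Changing $U(\tau)$ translates $\operatorname{Re}w$, while $\operatorname{Im}w=-y_\tau$ stays fixed. By (2.1),
$$w\,Ge_\sigma=w\,\mathsf p+\mathsf q,\qquad\mathsf p=G^{(\tau)}e_\sigma,\qquad\mathsf q=\psi_\tau(\sigma)\psi_\tau .$$

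We first exclude cancellation between the two terms. Set $\varsigma=e^{-3\upsilon N}y/(y+y_\tau)$. Suppose that two resonant values $w_1,w_2$ satisfy $\|w_i\mathsf p+\mathsf q\|\le\varsigma\|\mathsf q\|$. Then $|w_1|\|\mathsf p\|\ge\|\mathsf q\|/2$, so
$$|w_1-w_2|\le4\varsigma|w_1|\le4ye^{-3\upsilon N}.$$
By (7.3), the expected number of resonant sites with such a cancellation is $\lesssim e^{-\upsilon N}$.

By Lemma 7.1, with probability tending to one there is a resonant site $\tau$ without cancellation. We may also assume that $|G(\sigma,\sigma)|\le1$. Then
$$y_\sigma\ge\eta\|Ge_\sigma\|^2\ge\frac{\varsigma^2t^2e^{-2\upsilon N}y_\tau}{(y+y_\tau)^2}=e^{4\upsilon N}\frac{y^4y_\tau}{(y+y_\tau)^4}\ge e^{3\upsilon N}\min\Big\{v,\frac{y^4}{\eta_0^3}\Big\},$$
where we used $v\le y_\tau\le\eta_0$.

The widths of all sites have the same law. The hypothesis of Section 7.2 therefore holds with $v$ replaced by the right side. It holds trivially for $v=\eta$. After a bounded number of iterations, we obtain $y_\sigma\ge y^4/\eta_0^3\ge\gamma e^{-\kappa N}$ with probability tending to one. ∎

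## 8. From the Resolvent to Eigenvectors

In this section we prove Lemma 2.6. Let $E_J$ be the center of the window containing $E$, and set $\delta_J=(2^N\rho(E_J))^{-1}$. Fix a large constant $\Lambda$.

*Step 1.* We show that $|\hat E-E|\le3\Lambda\delta_J$ with probability at least $1-C/\Lambda-o(1)$. With $C_0$ the constant in (2.4), set $\chi(u)=\mathbf 1\{|u-E|\le C_0+1\}/\rho(u)$ and
$$Z(\eta)=\operatorname{avg}_\tau\chi(U(\tau))\operatorname{Im}G(\tau,\tau;E+\mathrm i\eta).$$
Let $\eta$ be $\Lambda\delta_J$ or $2\Lambda\delta_J$. Integrating (2.1) over $U(\tau)$ and using (2.4) gives $\mathbb EZ=\pi-o(1)$. By Lemma 3.3 and the operator bound $(\operatorname{Im}G)^2\le\eta^{-1}\operatorname{Im}G$,
$$\mathbb EZ^2\le\pi^2+\mathbb E\operatorname{avg}_{\tau,\tau'}\chi(U(\tau))\chi(U(\tau'))(\operatorname{Im}G(\tau,\tau'))^2\le\pi^2+\mathbb E\frac{\|\chi\|_\infty Z}{2^N\eta}\le\pi^2+\frac C\Lambda .$$
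So both values of $Z$ lie in $[3,3.3]$ with the stated probability. If there were no eigenvalue within $3\Lambda\delta_J$ of $E$, the spectral theorem would give $Z(2\Lambda\delta_J)\ge\frac{20}{13}Z(\Lambda\delta_J)$, a contradiction.

*Step 2.* Let $\phi$ be a unit eigenvector whose eigenvalue $E'$ is within $N^{-4}$ of $\mathcal R$. Then $\phi=-K(E')X\phi$ and $\|X\phi\|=\|(H_0-E')\phi\|\le CN$. By Lemma 2.1, with probability $1-o(1)$, every such eigenvector satisfies
$$\|(U-E')\phi\|=\Gamma\|A\phi\|\le CN^{2/3}.$$
Its mass on $\{|U-E'|>N^{3/4}\}$ is therefore $o(1)$.

*Step 3.* Consider all eigenpairs $(E',\phi)$ with $|E'-E|\le3\Lambda\delta_J$. We bound their total expected mass on the sites where $\mathcal B_\sigma(E')$ holds and $|U(\sigma)-E'|\le N^{3/4}$.

The eigenvalues with $\phi(\sigma)\ne0$ solve $U(\sigma)=E'+\Sigma_\sigma(E')$. The derivative of the right side is $\|\psi_\sigma(E')\|^2=\phi(\sigma)^{-2}$. Changing variables from $U(\sigma)$ to $E'$, we find that the expected mass is
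$$6\Lambda\operatorname{avg}_\sigma\mathbb E\Big[\frac{\rho(E'+\Sigma_\sigma(E'))}{\rho(E_J)}\,\mathbf 1\big\{\mathcal B_\sigma(E'),\ |\Sigma_\sigma(E')|\le N^{3/4}\big\}\Big],$$
where $E'$ is now uniform within $3\Lambda\delta_J$ of $E$.

The laws of $E'$ and $E$ differ by at most $e^{-cN}$ in total variation. The ratio of densities is at most $C$ when $|\Sigma_\sigma|\le C_0$, and at most $e^{CN^{3/4}}$ in any case. By (2.4) at $\eta=0$, the display is at most
$$C\Lambda\Big(\max_\sigma\mathbb P(\mathcal B_\sigma(E))+e^{CN^{3/4}-cN}\Big)=o(1).$$
Combining the three steps and letting $\Lambda\to\infty$ proves Lemma 2.6. ∎

## 9. Entanglement Entropy

We conclude with the proof of Theorem 1.5. By symmetry, assume that $f\le1/2$. Regard a vector on $Q$ as a matrix with $n=2^{\lfloor fN\rfloor}$ rows. Then $\mathcal S_f$ is the Shannon entropy of its squared singular values.

By Fannes' inequality [Fan73], changing a unit vector by $o(1)$ changes $\mathcal S_f$ by $o(N)$. For $\epsilon>\epsilon_c$, the claim thus follows from Theorem 1.2. Let $\epsilon<\epsilon_c$, fix $\kappa<\min\{s,\epsilon^2\}/10$, and set $\mathcal V=e^{Ns}=2^Nr\gamma$.

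*Step 1.* Apply Lemma 2.6 to (2.7) and (2.5) at $\eta=0$, taking $F$ to be the rest of the row, and then the rest of the column, through $\sigma$. By (2.3), we obtain a restriction $\phi'$ of $\phi_E$, with $\|\phi'-\phi_E\|\to0$ in probability, that has the following properties.

- It is supported in $S$.
- Its nonzero entries have squares between $e^{-\kappa N}/\mathcal V$ and $e^{\kappa N}/\mathcal V$.
- Its rows and columns have squared norms at most $\nu=e^{2\kappa N}(2/\mathcal V+1/n)$.

In particular, its rank is at most $\min\{n,\mathcal Ve^{\kappa N}\}$. This gives the upper bound on $\mathcal S_f$.

For the lower bound, set $\varsigma=\sqrt\nu\,e^{5\kappa N}$. It suffices to show that, with probability tending to one, the squares of the singular values of $\phi'$ above $\varsigma$ sum to less than $\kappa$. Suppose that they do not.

*Step 2.* Keep each entry of $\phi'$ independently with probability $p=e^{-3\kappa N}$. Divide the kept entries by $p$ and round them to multiples of $e^{-10N}$. By Lemma 3.2, with $R=\sqrt\nu/p$ and $v=\nu/p$, and by Markov's inequality, some outcome $\tilde\phi$ has at most $2\mathcal Ve^{-2\kappa N}$ nonzero entries and satisfies
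$$\|\tilde\phi-\phi'\|_{\mathrm{op}}\le\varsigma e^{-\kappa N}.$$
Such a matrix belongs to a deterministic family of cardinality at most $\exp(CN\mathcal Ve^{-2\kappa N})$.

Let $\mathsf m$ be the part of the singular value decomposition of $\tilde\phi$ with singular values at least $\varsigma/2$. Weyl's inequality gives $\kappa/2\le\|\mathsf m\|^2\le2$ for its Hilbert–Schmidt norm. Its trace norm is at most $2\|\mathsf m\|^2/\varsigma$, so
$$\langle\mathsf m,\phi'\rangle\ge\|\mathsf m\|^2(1-2e^{-\kappa N})\ge\kappa/3 .$$

*Step 3.* The set $F=\{\sigma:\mathsf m(\sigma)^2\ge e^{-2\kappa N}/\mathcal V\}$ is determined by $\tilde\phi$, and $|F|\le2\mathcal Ve^{2\kappa N}$. Since $\|\phi'\|_1\le(\mathcal Ve^{\kappa N})^{1/2}$, the sites outside $F$ contribute at most $e^{-\kappa N/2}$ to $\langle\mathsf m,\phi'\rangle$. Hence $\|\mathbf 1_F\phi'\|^2\ge\kappa^2/32$, and $F$ contains at least
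$$j=\big\lceil\kappa^2\mathcal Ve^{-\kappa N}/32\big\rceil$$
sites of $S$.

Sites belong to $S$ independently, with probability at most $e^{-N\epsilon_0^2/2}$. A fixed set $F$ of the above size thus contains $j$ of them with probability at most
$$\big(e|F|e^{-N\epsilon_0^2/2}/j\big)^j\le e^{-j}.$$
Since $N\mathcal Ve^{-2\kappa N}=o(j)$, a union bound over $\tilde\phi$ shows that the supposition in Step 1 has probability $o(1)$. As $\kappa$ is arbitrary, Theorem 1.5 follows. ∎
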